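# The Hanf number below the continuum can exceed $\aleph_{\omega_1}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Shelah's conjecture states that if $\aleph_{\omega_1}<2^{\aleph_0}$, then every sentence of $L_{\omega_1,\omega}$ with a model of size $\aleph_{\omega_1}$ has a model of size $2^{\aleph_0}$. Shelah proved this consistent. We prove that its negation is also consistent, without large cardinals. The counterexample can be a single sentence of Transition Algebra in a finite signature, or a complete sentence of $L_{\omega_1,\omega}$. We obtain it by forcing $\lambda_{\omega_1}(\aleph_0)>\aleph_{\omega_1}$, which answers the main question of Shelah's *Borel sets with large squares*.

## 1. Introduction

Transition Algebra (TA) is many-sorted first-order logic with composition, union and Kleene star on binary relations. Hashimoto and Găină [3] prove the downward Löwenheim–Skolem theorem for TA. They refute the upward theorem using signatures as large as the model.

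For a fixed countable signature the upward problem is different. Every TA sentence translates into $L_{\omega_1,\omega}$, so by Morley's theorem a model of size $\beth_{\omega_1}$ yields arbitrarily large models. Below the continuum the expected answer has been the following.

> **Shelah's conjecture.** If $\aleph_{\omega_1}<2^{\aleph_0}$, every sentence of $L_{\omega_1,\omega}$ with a model of size $\aleph_{\omega_1}$ has a model of size $2^{\aleph_0}$.

### Previous results

Let $M$ be a structure in a countable vocabulary. The *splitting rank* of a finite nonempty $u\subseteq M$ is defined as follows [7, Definition 1.1].

- $\mathrm{rk}(u)\ge0$ if no $a\in u$ satisfies a quantifier-free formula over $u\setminus\{a\}$ that has only countably many solutions.
- $\mathrm{rk}(u)\ge\alpha+1$ if, whenever $a\in u$ satisfies a quantifier-free formula over $u\setminus\{a\}$, some $a'\ne a$ satisfies it too and $\mathrm{rk}(u\cup\{a'\})\ge\alpha$.
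- Limit stages are treated as usual.

Put $\mathrm{rk}(M)=\sup_u(\mathrm{rk}(u)+1)$. Let $\lambda_\alpha(\aleph_0)$ be the least cardinal on which every such structure has rank at least $\alpha$. Shelah [6, 7] proved:

1. $\lambda_\omega(\aleph_0)=\aleph_\omega$ and $\aleph_{\omega_1}\le\lambda_{\omega_1}(\aleph_0)\le\beth_{\omega_1}$.
2. A sentence of $L_{\omega_1,\omega}$ with a model of size $\lambda_{\omega_1}(\aleph_0)$ has one of size $2^{\aleph_0}$.
3. The conjecture holds after adding more than $\aleph_{\omega_1}$ Cohen reals to a model of GCH. (Hrushovski and Veličković later proved this independently.)
4. Under $\mathrm{MA}+2^{\aleph_0}>\mu$, we have $\mu\ge\lambda_{\omega_1}(\aleph_0)$ if and only if every Borel subset of the plane containing a square $A\times A$ with $|A|=\mu$ contains a perfect square.

Shelah reports having these results by 1980/81 and being unable to decide whether ZFC proves $\lambda_{\omega_1}(\aleph_0)=\aleph_{\omega_1}$. The problem is restated in [8, Question 1.27], [1, §7.2] and [5]. Sinapova and Souldatos [10] showed that the analogue with $2^{\aleph_1}$ in place of $2^{\aleph_0}$ can fail, and Marangelis [5] extended this to $2^{\aleph_{\alpha+1}}$ for countable $\alpha$. Their sentences always have models of size $2^{\aleph_0}$.

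### New results

**Theorem A.** Assume GCH. Let $\lambda$ be an uncountable successor cardinal with no inaccessible cardinal below it. There is a cofinality-preserving forcing $\mathbb P$ of size $\lambda$ that adds a structure on $\lambda$, in a countable vocabulary, in which every three-element set has finite splitting rank. In the extension,
$$\lambda_{\omega_1}(\aleph_0)\ \ge\ \lambda_{\omega+3}(\aleph_0)\ >\ \lambda .$$

By fact 1, the index $\omega+3$ cannot be lowered to $\omega$.

**Theorem B.** There are a TA sentence $\psi$ in a finite signature and a complete sentence $\varphi$ of $L_{\omega_1,\omega}$, both independent of $\lambda$, such that in every ccc extension of $V^{\mathbb P}$:

- $\psi$ has a model of size $\lambda$, and so does $\varphi$ if $\mathrm{MA}+2^{\aleph_0}>\lambda$ holds;
- neither has a model of size $\lambda^{+(\omega+3)}$ or larger.

**Corollary C.** If ZFC is consistent, so is $\mathrm{ZFC}+\mathrm{MA}+2^{\aleph_0}>\aleph_{\omega_1}$ together with all of the following.

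1. Both $\psi$ and $\varphi$ have models of size $\aleph_{\omega_1}$ and no model of size $2^{\aleph_0}$.
2. Some Borel subset of the plane contains a square of size $\aleph_{\omega_1}$ and no perfect square.
3. Some colouring of $\aleph_{\omega_1}\times\aleph_{\omega_1}\times\aleph_{\omega_1}$ with countably many colours is constant on no product of three infinite sets.

Hence Shelah's conjecture is independent of ZFC, already for TA sentences and already for complete sentences.

### Method

In the known ZFC constructions, moving a value from $\mu^+$ down to $\mu$ uses up one element of a tuple as a parameter. The rank therefore grows with the number of cardinals passed.

We avoid this loss by alternating two operations. First, a value depending on three points is bounded by a value depending on only two of them. Second, the remaining point maps that bound into $\mu$, in such a way that two different points agree only finitely often. The new values depend on the same three points. So the descent ends after finitely many steps, and the triple determines how many.

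The second operation generalizes Zapletal's strongly almost disjoint functions [11], and our forcing adapts Baumgartner's thinning-out method [2]. Reducing arity by forcing is in the spirit of [9]. Lemma 2.2 is a case of Shelah's ccc preservation argument [7]. Section 6 uses a Fraïssé class with finite closures, as in [4].

Throughout, $q\le p$ means that $q$ is the stronger condition.

## 2. Rankings

Suppose each finite $u\subseteq X$ with $|u|\ge3$ is assigned numbers $h(u),c(u)\in\omega$ and an element $s(u)\in u$. Call two distinct such sets $u,u'$ *twins* if
$$c(u)=c(u')\quad\text{and}\quad u\setminus\{s(u)\}=u'\setminus\{s(u')\}.$$
We call $(h,c,s)$ a **ranking** on $X$ if $h(u\cup u')<h(u)$ for all twins $u,u'$. A ranking restricts to subsets and remains a ranking in every forcing extension.

**Lemma 2.1.** If $\lambda$ carries a ranking, then it carries a structure in a countable vocabulary in which all triples have finite rank, and $\lambda_{\omega+3}(\aleph_0)>\lambda$.

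*Proof.* For $j\ge3$ and $k<\omega$, let $R_{j,k}(x_1,\dots,x_j)$ say that $u=\{x_1,\dots,x_j\}$ has $j$ elements, $c(u)=k$ and $s(u)=x_j$.

We show $\mathrm{rk}(u)\le h(u)$ by induction on $h(u)$. If $\mathrm{rk}(u)\ge h(u)+1$, apply the definition of rank to $s(u)$ and $R_{|u|,c(u)}$. This gives a twin $u'$ with $\mathrm{rk}(u\cup u')\ge h(u)>h(u\cup u')$, contrary to the induction hypothesis.

So triples have finite rank, pairs have rank at most $\omega$, and singletons have rank at most $\omega+1$. ∎

**Lemma 2.2.** Let $\kappa=(\beth_{\omega+2})^+$, computed in the ground model. Then $\kappa$ carries no ranking in any ccc extension.

*Proof.* Work below a condition forcing that $(\dot h,\dot c,\dot s)$ is a ranking on $\kappa$. For each $u$, let $h^*(u)$ be the least value that some condition forces for $\dot h(u)$. Choose $q_u$ forcing this value, forcing $\dot c(u)=c^*(u)$, and forcing that $\dot s(u)$ is the $k^*(u)$-th element of $u$.

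By the Erdős–Rado theorem, $(h^*,c^*,k^*)$ is constant on the triples from some set of size $\beth_\omega$. Let $n$ be the value of $h^*$ there. Finitely many further applications give a subset $H$ of order type $\omega_2$ such that, for $3\le j\le n+4$, the function $(h^*,c^*,k^*)$ has a constant value $(h_j,c_j,k_j)$ on $[H]^j$.

Fix $j$ with $3\le j\le n+3$. Choose $v\in[H]^{j-1}$ and an uncountable $I\subseteq H\setminus v$ such that every $a\in I$ is the $k_j$-th element of $v\cup\{a\}$. By the ccc, there are distinct $a,a'\in I$ with $q_{v\cup\{a\}}$ and $q_{v\cup\{a'\}}$ compatible. A common extension forces the two sets to be twins, so it forces $\dot h(v\cup\{a,a'\})<h_j$. Hence $h_{j+1}<h_j$.

This gives $n+1$ strict decreases starting from $h_3=n$, which is impossible. ∎

**Lemma 2.3.** There is a TA sentence $\psi$ in a finite signature whose models have exactly those infinite cardinalities that carry a ranking.

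*Proof.* Use sorts $X,S,N$, one transition label $\varrho$, constants $0:N$ and $\emptyset:S$, and operations
$$\mathrm{suc}:N\to N,\qquad \mathrm{add}:S\times X\to S,\qquad \mathrm{mem}:X\times S\to N,$$
$$h,c:S\to N,\qquad s,i:S\to X,\qquad j:N\to X.$$
Write $x\in u$ for $\mathrm{mem}(x,u)=0$, and $m<n$ for $\varrho^*(\mathrm{suc}\,m,n)$. The sentence says:

- $\mathrm{suc}$ is injective and omits $0$, $\varrho$ is its graph on $N$, and $\forall n\,\varrho^*(0,n)$;
- $\in$ is extensional, $\emptyset$ has no members, and the members of $\mathrm{add}(u,x)$ are $x$ and the members of $u$;
- $h,c,s$ satisfy the ranking axioms on the elements of $S$ with at least three members, where the union of twins $u,u'$ is written $\mathrm{add}(u,s(u'))$;
- $i$ and $j$ are injective.

In a model, $N$ is a copy of $\omega$, and each finite subset of $X$ is represented by exactly one element of $S$. So $X$ carries a ranking, and the model has size $|X|$. Conversely, a ranking on an infinite set $X$ gives a model with $S=[X]^{<\omega}$ and $N=\omega$. ∎

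## 3. Reduction systems

Fix an uncountable successor cardinal $\lambda$ with no weakly inaccessible cardinal below it. The letter $\mu$ ranges over the infinite cardinals below $\lambda$. Write $\langle\cdot,\cdot\rangle$ for Gödel pairing, under which every infinite cardinal is closed. For $\omega\le\gamma<\lambda$, fix an injection $e_\gamma:\gamma\to|\gamma|$.

**Lemma 3.1.** There is an injective function $g$ on the infinite cardinals below $\lambda$ with $g(\mu)<\mu$.

*Proof.* By induction on infinite cardinals $\delta<\lambda$, we construct such a function $g_\delta$ on the infinite cardinals $\le\delta$. The last of these functions is $g$.

Put $g_\omega(\omega)=0$. For $\delta=\rho^+$, extend $g_\rho$ by $\delta\mapsto\rho$.

For singular $\delta$, take an increasing continuous sequence of cardinals $(\delta_i)_{i\le\operatorname{cf}\delta}$ ending in $\delta$, with $\delta_0>\operatorname{cf}\delta$. Send $\mu\le\delta_0$ to $\langle0,g_{\delta_0}(\mu)\rangle$. Send $\delta_i$ to $\langle1,i\rangle$ for $i>0$. Send $\mu\in(\delta_i,\delta_{i+1})$ to $\langle2+i,g_{\delta_{i+1}}(\mu)\rangle$. ∎

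Fix such a $g$. Suppose we are given

- finite sets $t(\gamma,z)\subseteq|\gamma|$, for $\omega\le\gamma<\lambda$ and $z<\lambda$, and
- functions $b_{n,\mu}:[\lambda]^2\to[\mu,\mu^+)$, for $n<\omega$ and all $\mu$.

Fix a triple $w\in[\lambda]^3$. A *node* is a pair $(n,v)$ with $n<\omega\le v<\lambda$, and $n$ is its *depth*. Given a node, put $\mu=|v|$ and
$$\gamma_z=b_{n,\mu}(w\setminus\{z\})\quad(z\in w),\qquad \gamma^*=\max_{z\in w}\gamma_z .$$
The node *uses* the three ordinals $\gamma_z$. It is *dominated* if $v<\gamma^*$. Its *children* are

- $g(\mu)$;
- $e_{\gamma^*}(v)$, if the node is dominated;
- the elements of the three sets $t(\gamma_z,z)$.

All children are ordinals below $\mu$.

The **computation** $C(w)$ is the least set of nodes with the following two properties. It contains $(0,v)$ for each infinite ordinal $v\in w$. If it contains $(n,v)$, it contains $(n+1,v')$ for each infinite child $v'$ of $(n,v)$.

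There are finitely many nodes at each depth, and the largest ordinal occurring strictly decreases with the depth. So $C(w)$ is finite.

Call $(t,b)$ a **reduction system** on $\lambda$ if:

- **(R1)** for $z\ne z'$, the set $F(z,z')=\{\gamma:t(\gamma,z)=t(\gamma,z')\}$ is finite;
- **(R2)** for every triple $w$, every node of $C(w)$ is dominated.

**Proposition 3.2.** If there is a reduction system on $\lambda$, then $\lambda$ carries a ranking.

*Proof.* Let $\mathfrak A=(H(\lambda^+),\in,g,e,t,b)$. Consider a game whose positions are finite sets $u\subseteq\lambda$. Player I chooses $a\in u$ and a formula, with parameters from $u\setminus\{a\}$, that $a$ satisfies in $\mathfrak A$. Player II must answer with some $a'\in\lambda\setminus u$ satisfying the same formula. The next position is $u\cup\{a'\}$. The game stops when II cannot answer.

*Claim.* If $w\subseteq u$ is a triple, then from position $u$ Player I can limit II to $6|C(w)|$ answers.

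Let $P$ be the set of II's answers so far. It is disjoint from $w$. Call an object *named* if it is definable in $\mathfrak A$ from parameters in $P$. Natural numbers are always named.

Player I goes through the nodes $(n,v)\in C(w)$ in order of decreasing depth, and gets each $v$ named in six rounds. When $(n,v)$ is reached, its children are already named. Hence $\mu=|v|$ is named, since $g$ is injective. So is each finite set $T_z=t(\gamma_z,z)$.

For $z\in w$, consider the formula in the variable $\zeta$
$$t\big(b_{n,\mu}(w\setminus\{z\}),\ \zeta\big)=T_z .$$
It is satisfied by $z$, and it can be written with parameters from $P\cup(w\setminus\{z\})$. Player I plays $z$ with this formula twice. The two answers $z',z''$ are distinct, and $\gamma_z\in F(z',z'')$. This is a named finite set of ordinals, so $\gamma_z$ is now named.

After this has been done for all three $z\in w$, the ordinal $\gamma^*$ is named. By (R2), $e_{\gamma^*}(v)$ is a child of the node, so it is named. Since $e_{\gamma^*}$ is injective, $v$ is named.

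At the end all elements of $w$ are named. Player I plays one of them with its defining formula, and II cannot answer. This proves the claim.

For $|u|\ge3$, let $h(u)$ be the least $n$ such that I has a strategy from $u$ allowing at most $n$ answers. Let $s(u)$ be the element chosen in the first move of such a strategy. Let $c(u)$ code the formula of that move, with its parameters listed as $u\setminus\{s(u)\}$ in increasing order.

If $u'$ is a twin of $u$, then $s(u')$ is a legal answer to this move. Hence $h(u\cup u')<h(u)$. ∎

**Proposition 3.3.** If there is a reduction system on $\lambda>\aleph_{\omega_1}$, then the colouring in Corollary C(3) exists.

*Proof.* We use the following consequence of (R1).

> (†) If $Z$ is infinite and $t$ takes finitely many values on $\Gamma\times Z$, then $\Gamma$ is finite.

Indeed, if there are $m$ values and $z_0,\dots,z_m\in Z$ are distinct, then $\Gamma\subseteq\bigcup_{i<j}F(z_i,z_j)$.

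For $x<\aleph_{\omega_1}$, let $\alpha(x)$ be the least infinite $\alpha$ with $x<\aleph_\alpha$. This ordinal is countable. For distinct $x_0,x_1,x_2$, put $w=\{x_0,x_1,x_2\}$ and $\alpha^*=\max_i\alpha(x_i)$. The colour of $(x_0,x_1,x_2)$ records:

- (a) the sets $t(\alpha(x_i),x_j)\subseteq\omega$, for $i,j<3$;
- (b) the set of pairs $(n,e_{\alpha^*}(\beta))$ such that some $(n,v)\in C(w)$ has $|v|=\aleph_\beta$;
- (c) the set of natural numbers that belong to $w$ or are children of nodes of $C(w)$.

There are countably many colours. Colour the triples with repetitions arbitrarily.

Suppose the colour is constant on $X_0\times X_1\times X_2$, with each $X_i$ infinite. Shrinking, we may assume the $X_i$ are disjoint. By (a) and (†), $\alpha$ takes finitely many values on each $X_i$, so we may also assume it is constant on each. By (b), the finite set $\Sigma=\{(n,|v|):(n,v)\in C(w)\}$ is then the same for all $w$ from the product.

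As $w$ ranges over the product, let $V_n$ collect all $v$ with $(n,v)\in C(w)$, and let $W_n$ collect the children of these nodes. For large $n$ both sets are empty.

Suppose $W_n$ is finite. For $(n,\mu)\in\Sigma$ we have $t(b_{n,\mu}(w\setminus\{z\}),z)\subseteq W_n$, for every $w$ from the product and every $z\in w$. By (†), only finitely many ordinals are used by nodes of depth $n$. Each $v\in V_n$ equals $e_\gamma^{-1}(\xi)$ for one of these ordinals $\gamma$ and some $\xi\in W_n$. So $V_n$ is finite. If $n>0$, then (c) shows that $W_{n-1}$ is finite.

By downward induction $V_0$ is finite. Together with (c), this makes each $X_i$ finite, a contradiction. ∎

## 4. Forcing a reduction system

In Sections 4 and 5 assume GCH, and keep $\lambda,g,e$ as above. Let $\mathrm{Reg}$ be the set of infinite regular cardinals $\le\lambda$. Each of them is $\omega$ or a successor cardinal.

### 4.1 Approximations to $t$

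There are two sorts of *objects*, regarded as disjoint: *points* $z<\lambda$ and *arguments* $\gamma\in[\omega,\lambda)$.

For infinite cardinals $\rho\le\mu^+$, put
$$L^\mu_\rho=\{\langle g(\rho)+1,\xi\rangle:\xi<\rho\}\ \text{ if }\rho\le\mu,\qquad L^\mu_{\mu^+}=\{\langle0,\xi\rangle:\xi<\mu\}.$$
For fixed $\mu$ these sets are pairwise disjoint. The set $L^\mu_\rho$ is contained in $\min(\rho,\mu)$ and has that cardinality. Its elements are the *$\mu$-labels of level $\rho$*. The level of a label may be singular.

For a set $T$ of $\mu$-labels, $T^{\ge\kappa}$ denotes the set of its labels of level at least $\kappa$. We put $T^{\ge\infty}=\emptyset$.

Let $\mathbb P_0$ consist of the pairs $a=(\ell,t)$ satisfying the following.

- **(A1)** $\ell$ gives each object a *level* in $\mathrm{Reg}\cup\{\infty\}$. An argument $\gamma$ has level $\infty$ or level at most $|\gamma|^+$. For each $\kappa\in\mathrm{Reg}$, fewer than $\kappa$ objects have level $\le\kappa$.
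- **(A2)** Each $t(\gamma,z)$ is a finite set of $|\gamma|$-labels, all of level at least $\ell(\gamma,z):=\max(\ell(\gamma),\ell(z))$.

Thus a condition decides the labels of the final $t(\gamma,z)$ down to level $\ell(\gamma,z)$.

Put $(\ell',t')\le(\ell,t)$ if the following hold.

- **(O1)** $\ell'\le\ell$ pointwise.
- **(O2)** $t'(\gamma,z)^{\ge\ell(\gamma,z)}=t(\gamma,z)$ for all $\gamma,z$.
- **(O3)** Suppose $\kappa\in\mathrm{Reg}$, $\kappa\le|\gamma|^+$ and $\ell'(\gamma)\le\kappa<\ell(\gamma)$. If $z\ne z'$ and $\ell(z),\ell(z')\le\kappa$, then $t'(\gamma,z)^{\ge\kappa}\ne t'(\gamma,z')^{\ge\kappa}$.

This relation is transitive. For (O3), apply it at the step where the level of $\gamma$ first becomes $\le\kappa$. By (O2), the two sets do not change afterwards.

**Lemma 4.1 (lowering).** If $(\ell,t)\in\mathbb P_0$ and $\ell'\le\ell$ satisfies (A1), there is $t'$ with $(\ell',t')\le(\ell,t)$ in $\mathbb P_0$.

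*Proof.* If $\ell'(\gamma)=\ell(\gamma)$, leave $t(\gamma,\cdot)$ unchanged.

Otherwise, let $\rho=|\gamma|^+$ if $\ell(\gamma)=\infty$, and let $\rho$ be the cardinal predecessor of $\ell(\gamma)$ if not. By (A1), the set $Z$ of points with $\ell(z)\le\rho$ has size at most $\min(\rho,|\gamma|)$. For each $z\in Z$, add to $t(\gamma,z)$ one label of level $\rho$, using different labels for different points. No set $t(\gamma,z)$ had a label of this level before.

Since $\ell'(\gamma)\le\rho<\ell(\gamma)$, both (A2) and (O2) hold. In (O3) we have $\kappa\le\rho$, so $z,z'\in Z$ and the new labels separate them. ∎

**Limits.** Along a decreasing sequence in $\mathbb P_0$, the level of each object is eventually constant. By (A2) and (O2), so is each $t(\gamma,z)$. We call the pair of eventual values the *limit*. If the limit satisfies the size bound in (A1), then it is a condition and a lower bound, because each instance of the other requirements involves only finitely many objects.

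### 4.2 The forcing $\mathbb P$

For a triple $w$ of points, let $\ell(w)$ be the largest level of its members.

For $\kappa\in\mathrm{Reg}$, call an infinite ordinal $v$ *$\kappa$-visible* if $|v|^+\ge\kappa$. Define $C_\kappa(w)$ like $C(w)$, but keep only $\kappa$-visible ordinals at each depth. Children are smaller than their parents. So for $\kappa\le\kappa'$, the set $C_{\kappa'}(w)$ consists of those $(n,v)\in C_\kappa(w)$ with $v$ $\kappa'$-visible.

A condition in $\mathbb P$ is a triple $p=(\ell,t,b)$ such that:

- **(P1)** $a^p:=(\ell,t)$ belongs to $\mathbb P_0$.
- **(P2)** Each $b_{n,\mu}$ is a function from $[\{z:\ell(z)\le\mu^+\}]^2$ to $[\mu,\mu^+)$.
- **(P3)** If $\ell(w)<\infty$, then each node of $C_{\ell(w)}(w)$ is dominated and uses only arguments of level $\le\ell(w)$.

The computation in (P3) is defined, since it consults $b_{n,\mu}$ only when $\ell(w)\le\mu^+$.

Put $q\le p$ if $a^q\le a^p$ and each $b^q_{n,\mu}$ extends $b^p_{n,\mu}$. The trivial condition has all levels equal to $\infty$. A condition is determined by fewer than $\lambda$ ordinals $\le\lambda$, so $|\mathbb P|=\lambda^{<\lambda}=\lambda$.

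Note that the nodes of depth $\le n$ in a computation depend on $b_{k,\mu}$ only for $k<n$.

**Lemma 4.2 (stability).** Suppose $(\ell',t')$ and $(\ell,t)$ satisfy (O1) and (O2), $b'$ extends $b$ at depths below $n$, and $\ell(w)\le\kappa\in\mathrm{Reg}$. Compute $C_\kappa(w)$ from $(t,b)$ and from $(t',b')$. Suppose that, in one of these computations, the nodes of depth $<n$ use only arguments $\gamma$ with $\ell(\gamma)\le\kappa$. Then the two computations have the same nodes of depth $\le n$.

*Proof.* For such $\gamma$ and for $z\in w$, (O2) gives $t'(\gamma,z)^{\ge\kappa}=t(\gamma,z)^{\ge\kappa}$. A label of level $\rho$ is an ordinal below $\rho$, so every $\kappa$-visible label has level at least $\kappa$. Hence the $\kappa$-visible children agree, and the lemma follows by induction on depth. ∎

In particular, when the components of a condition are extended, (P3) persists for every triple whose level does not change.

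**Lemma 4.3 (completion).** Let $p_0,p_1\in\mathbb P$, and let $a\in\mathbb P_0$ lie below $a^{p_0}$ and $a^{p_1}$. Suppose each $b^{p_0}_{n,\mu}\cup b^{p_1}_{n,\mu}$ is a function. Then there is $p\le p_0,p_1$ with $a^p\le a$.

*Proof.* We build $a=a_0\ge a_1\ge\cdots$ without changing the levels of points, and we define all $b_{n,\mu}$ at step $n$. Write $\ell(w)$ for the level of a triple in $a$. We consider only triples with $\ell(w)<\infty$, and "a node of $w$" means a node of $C_{\ell(w)}(w)$.

The induction hypothesis before step $n$ is that, computed from $a_n$, the nodes of $w$ of depth $<n$ are dominated and use only arguments of level $\le\ell(w)$. By Lemma 4.2, the nodes of depth $\le n$ will then not change later.

*Defining $b_{n,\mu}$.* If $(n,v)$ is a node of $w$ with $|v|=\mu$, then $\ell(w)\le\mu^+$. There are at most $\mu$ such triples $w$. So we can choose $\beta_\mu\in[\mu,\mu^+)$ above all these $v$. Let $b_{n,\mu}$ extend $b^{p_0}_{n,\mu}\cup b^{p_1}_{n,\mu}$ and take the value $\beta_\mu$ on all remaining pairs of points of level $\le\mu^+$.

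*Domination.* Let $(n,v)$ be a node of $w$ with $|v|=\mu$. If some pair from $w$ is one of the remaining pairs, the node is dominated.

Otherwise, two of the three pairs from $w$ lie in the domain of the same $b^{p_k}_{n,\mu}$. These two pairs cover $w$, so $\kappa:=\ell^{p_k}(w)\le\mu^+$. Thus $v$ is $\kappa$-visible and $(n,v)\in C_\kappa(w)$. By Lemma 4.2, this node also occurs in $C_\kappa(w)$ as computed in $p_k$. It is dominated by (P3) for $p_k$.

*Defining $a_{n+1}$.* Give each argument $\gamma$ the minimum of its current level and the levels $\ell(w)$ of the triples having a node of depth $n$ that uses $\gamma$. For such triples $\ell(w)\le|\gamma|^+$. For $\kappa\in\mathrm{Reg}$, fewer than $\kappa$ triples have level $\le\kappa$, and each uses finitely many arguments. So (A1) holds, and Lemma 4.1 gives $a_{n+1}$.

Each triple has only finitely many nodes over the whole construction, because the largest ordinal at each depth strictly decreases. The same count therefore shows that the limit of the $a_n$ satisfies (A1), also for $\kappa=\omega$. By Lemma 4.2, this limit together with $b$ is the required condition. ∎

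**Lemma 4.4.** $\mathbb P$ adds $(t,b)$ satisfying (R1) and (R2), with cardinalities computed in the ground model.

*Proof.* By Lemma 4.1, and Lemma 4.3 with $p_0=p_1$, the conditions giving a specified object level $\omega$ are dense.

Let $G$ be generic. Put $b_{n,\mu}=\bigcup_{p\in G}b^p_{n,\mu}$. Put $t(\gamma,z)=t^p(\gamma,z)$ for any $p\in G$ with $\ell^p(\gamma,z)=\omega$. This is well defined by (O2).

Given $z\ne z'$, take $p\in G$ giving both points level $\omega$. By (O3) with $\kappa=\omega$, the set $F(z,z')$ is contained in the finite set $\{\gamma:\ell^p(\gamma)=\omega\}$. This is (R1).

Given $w$, take $p\in G$ with $\ell^p(w)=\omega$. By (P3), $C(w)$ equals $C_\omega(w)$ as computed in $p$, and its nodes are dominated. This is (R2). ∎

## 5. Preservation of cofinalities

Fix $\nu\in\mathrm{Reg}$ with $\nu<\lambda$. An object is *low* in $p$ if its level is at most $\nu$. An argument $\gamma$ is *small* if $\gamma<\nu$. A small argument is either low or of level $\infty$, and all its labels have level at most $\nu$.

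Write $q\le_\nu p$ if $q\le p$ and every object that is low in $q$ has the same level in $p$.

**Lemma 5.1.** The limit of a $\le_\nu$-decreasing sequence of limit length less than $\nu^+$, with the union of the $b$-parts, is a condition and a $\le_\nu$-lower bound.

*Proof.* The size bound holds for $\kappa\le\nu$ because the low objects do not change. It holds for $\kappa\ge\nu^+$ by regularity. The level of each triple is eventually constant, so (P3) follows from Lemma 4.2. ∎

Given $q\le p$, we define $r=r(q,p)$, which takes its upper levels from $q$ and its lower levels from $p$. For small arguments $o$, put $\ell^r(o)=\ell^p(o)$. For all other objects put
$$\ell^r(o)=\min\big(\ell^p(o),\ \max(\ell^q(o),\nu^+)\big).$$
Let $t^r(\gamma,z)=t^q(\gamma,z)^{\ge\ell^r(\gamma,z)}$. Let $b^r$ be the restriction of $b^q$ to the domains required by (P2).

**Lemma 5.2.** $r\in\mathbb P$ and $r\le_\nu p$.

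*Proof.* We have $\ell^q\le\ell^r\le\ell^p$, and objects low in $r$ have the same level in $p$. Requirements (A1), (A2) and (P2) are immediate, as are (O1) and (O2) for $r\le p$.

In an instance of (O3) for $r\le p$, the sets $t^r(\gamma,z)^{\ge\kappa}$ and $t^r(\gamma,z')^{\ge\kappa}$ equal the corresponding sets for $q$. These differ by (O3) for $q\le p$.

For (P3), let $\kappa=\ell^r(w)<\infty$. If $\kappa\le\nu$, then $\ell^p(w)=\kappa$ and (P3) is inherited from $p$.

Suppose $\kappa\ge\nu^+$. Computed in $q$, the nodes of $C_\kappa(w)$ are dominated, and the arguments $\gamma$ they use satisfy $\ell^q(\gamma)\le\kappa\le|\gamma|^+$. These arguments are not small, so $\ell^r(\gamma)\le\kappa$. Since $a^q$ and $a^r$ satisfy (O1) and (O2), Lemma 4.2 shows that $r$ gives the same computation. ∎

**Lemma 5.3.** For every $p\in\mathbb P$ and every name $\tau$ for an ordinal, there are $p'\le_\nu p$ and a set $Y$ of size at most $\nu$ such that $p'\Vdash\tau\in Y$.

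*Proof.* Suppose not. We construct a $\le_\nu$-decreasing sequence $(p_i)_{i<\nu^+}$ with $p_0=p$, taking limits at limit stages. Given $p_i$, choose $q_i\le p_i$ deciding $\tau$ differently from all earlier $q_j$. This is possible because at most $\nu$ values have occurred. Put $p_{i+1}=r(q_i,p_i)$.

The $q_i$ are pairwise incompatible. We shall find two that are compatible.

**Step 1: a common root.** Let $S_i$ be the set of objects low in $q_i$. Let $U_i$ consist of the small arguments and the objects of level $\le\nu^+$ in $p_i$. Then
$$|S_i|<\nu,\qquad |U_i|\le\nu,\qquad S_i\subseteq U_{i+1},$$
and the sequence $(U_i)$ is increasing and continuous.

If $\operatorname{cf}i=\nu$, then $S_i\cap U_i\subseteq U_{i'}$ for some $i'<i$. By Fodor's lemma and $\nu^{<\nu}=\nu$, there is a set $R$ with $S_i\cap U_i=R$ for stationarily many $i$.

Among these, choose $i<j$ such that $q_i$ and $q_j$ agree on:

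- the levels of the objects in $R$;
- the labels of level $\le\nu$ in $t(\gamma,z)$, for $\gamma,z\in R$;
- the functions $b_{n,\mu}$ on pairs from $R$, for $\mu<\nu$.

This is possible because there are at most $\nu^{<\nu}=\nu$ choices for these data. For the last item, note that there is no such $\mu$ if $\nu=\omega$, and that otherwise $\nu$ is a successor cardinal.

Write $q=q_i$, $q'=q_j$, $r=p_{i+1}$, $S=S_i$ and $S'=S_j$. Then $q'\le r$. Since $S\subseteq U_j$, we have $S\cap S'=R$. Every small argument in $S\cup S'$ lies in $R$.

**Step 2: three facts.**

(i) $\ell^{q'}=\ell^q$ on $R$, $\ \ell^{q'}=\nu^+$ on $S\setminus R$, and $\ell^{q'}\le\ell^q$ outside $S$.

This follows from Step 1, from $q'\le r$ and from the definition of $\ell^r$.

(ii) If $\kappa\ge\max(\ell^q(\gamma,z),\nu^+)$, then $t^{q'}(\gamma,z)^{\ge\kappa}=t^q(\gamma,z)^{\ge\kappa}$.

For small $\gamma$ both sides are empty. Otherwise $\ell^r(\gamma,z)\le\kappa$, and both sides equal $t^r(\gamma,z)^{\ge\kappa}$. Together with Step 1, this gives $t^q(\gamma,z)=t^{q'}(\gamma,z)$ for $\gamma,z\in R$.

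(iii) If $z,z'\in R$ are distinct and $\gamma\in S\setminus R$, then $t^q(\gamma,z)^{\ge\nu^+}\ne t^q(\gamma,z')^{\ge\nu^+}$. The same holds with $S',q'$ in place of $S,q$.

Indeed, $z,z'\in U_i$ and $\gamma\notin U_i$. So (O3) for $q\le p_i$ applies with $\kappa=\nu^+$. For $q'$, use $p_j$.

**Step 3: amalgamation in $\mathbb P_0$.** Let $\ell=\min(\ell^q,\ell^{q'})$. Call $(\gamma,z)$ a *cross pair* if one of its entries lies in $S\setminus R$ and the other lies in $S'\setminus R$.

In a cross pair $\gamma$ is not small, so there are $\nu$ many $|\gamma|$-labels of level $\nu$. Fewer than $\nu$ of them occur in $t^q(\gamma,\cdot)$ or $t^{q'}(\gamma,\cdot)$, and there are fewer than $\nu$ cross pairs. For each cross pair, choose a label $\xi_{\gamma,z}$ of level $\nu$ that does not occur there, with different labels for different $z$. Put
$$t(\gamma,z)=\begin{cases}t^q(\gamma,z)&\text{if }\gamma,z\in S,\\ t^{q'}(\gamma,z)\cup\{\xi_{\gamma,z}\}&\text{if }(\gamma,z)\text{ is a cross pair},\\ t^{q'}(\gamma,z)&\text{otherwise.}\end{cases}$$
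Then $a=(\ell,t)$ satisfies (A1) and (A2). We check $a\le a^q$ and $a\le a^{q'}$. Clause (O1) is clear.

*(O2) for $q$.* This is trivial if $\gamma,z\in S$. Otherwise $\ell^q(\gamma,z)\ge\nu^+$, and (ii) applies.

*(O2) for $q'$.* We have $t(\gamma,z)=t^{q'}(\gamma,z)$, except possibly when $(\gamma,z)$ is a cross pair, or when both entries lie in $S$ but not both in $R$. In these two cases $\ell^{q'}(\gamma,z)=\nu^+$ by (i). In the first case the added label has level below $\nu^+$. In the second case (ii) applies.

*(O3) for $q'$.* If $\ell(\gamma)\le\kappa<\ell^{q'}(\gamma)$, then (i) gives $\gamma\in S\setminus R$ and $\kappa\le\nu$. So the points $z,z'$ in question lie in $S'$. If one of them is outside $R$, it forms a cross pair with $\gamma$, and its new label separates the two sets. If both lie in $R$, use (iii).

*(O3) for $q$.* Suppose $\ell(\gamma)\le\kappa<\ell^q(\gamma)$. Then $\gamma\notin S$ and $\ell(\gamma)=\ell^{q'}(\gamma)$.

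If $\kappa\le\nu$, then $\gamma\in S'\setminus R$ and $z,z'\in S$. Again a new label or (iii) separates the two sets.

If $\kappa\ge\nu^+$, then $\ell^r(z),\ell^r(z')\le\kappa<\ell^r(\gamma)$. So (O3) for $q'\le r$ applies. This suffices, because $t(\gamma,\cdot)$ and $t^{q'}(\gamma,\cdot)$ have the same labels of level $\ge\kappa$.

**Step 4: the $b$-parts.** For $\mu\ge\nu$ we have $b^q_{n,\mu}=b^r_{n,\mu}\subseteq b^{q'}_{n,\mu}$. For $\mu<\nu$, the domains of $b^q_{n,\mu}$ and $b^{q'}_{n,\mu}$ overlap only in pairs from $R$, where the functions agree.

By Lemma 4.3, $q$ and $q'$ are compatible. This is a contradiction. ∎

**Proof of Theorem A.** Let $\nu<\lambda$ be an infinite regular cardinal. Apply Lemma 5.3 $\nu$ times, using Lemma 5.1 at limit stages and at the end. This shows that, in the extension, the range of every function from $\nu$ to the ordinals is contained in a ground-model set of ground-model size at most $\nu$. So no regular cardinal above $\nu$ acquires cofinality $\nu$.

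Since $|\mathbb P|=\lambda$, regular cardinals above $\lambda$ stay regular. Hence $\mathbb P$ preserves all cofinalities and cardinals.

By Lemma 4.4, the extension contains a reduction system on $\lambda$. Now apply Proposition 3.2 and Lemma 2.1. ∎

## 6. A complete sentence

This section is in ZFC. Let $K$ be the class of finite structures $(A,f,h,c,s)$ of the following kind. The function $f$ assigns a subset of $A$ to each nonempty subset of $A$. The functions $h,c,s$ are assignments as in Section 2, subject to:

- **(K1)** If $h(u)=0$, then $s(u)\in f(u\setminus\{s(u)\})$.
- **(K2)** If $u,u'$ are twins and $h(u)>0$, then $h(u\cup u')<h(u)$.

We code these structures in a countable relational vocabulary. There are countably many isomorphism types. A subset $B$ is *closed* if $f(v)\subseteq B$ for all nonempty $v\subseteq B$. Write $B\preceq A$ if $B$ is a closed substructure of $A$. The empty structure is allowed.

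**Amalgamation.** Suppose $A\preceq B_0,B_1$ and $B_0\cap B_1=A$. Call a subset of $B_0\cup B_1$ *mixed* if it is contained in neither $B_0$ nor $B_1$. We always give mixed sets pairwise distinct $c$-values that are not used in $B_0$ or $B_1$.

Then the only twins with a mixed union have the form $v\cup\{a_0\}$ and $v\cup\{a_1\}$, where
$$v\subseteq A,\qquad a_k=s(v\cup\{a_k\})\in B_k\setminus A .$$
Call these twins *critical*. Both have $h>0$, by (K1) and because $A$ is closed. A mixed set is the union of at most one critical pair.

To amalgamate in $K$, put $f(v)=B_0\cup B_1$ for mixed $v$. For mixed $u$ with $|u|\ge3$, put $h(u)=0$ and choose $s(u)$ so that $u\setminus\{s(u)\}$ is still mixed.

**The sentence.** Let $\varphi\in L_{\omega_1,\omega}$ say:

- every finite set lies in a finite closed substructure that belongs to $K$;
- for $A\preceq B$ in $K$, every embedding of $A$ with closed image extends to an embedding of $B$ with closed image.

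The Fraïssé construction gives a countable model. For any two models, the isomorphisms between finite closed substructures form a back-and-forth system. So $\varphi$ is complete.

**Lemma 6.1.** Every model of $\varphi$ carries a ranking.

*Proof.* Enumerate each of the finite sets $f(v)$. Refine $c(u)$ so that it also records $h(u)$ and, when $h(u)=0$, the index of $s(u)$ in $f(u\setminus\{s(u)\})$. Now sets with $h=0$ have no twins, and (K2) handles the other sets. ∎

**Lemma 6.2.** Assume $\mathrm{MA}+2^{\aleph_0}>\lambda$. If $\lambda$ carries a ranking $(h_0,c_0,s_0)$, then $\varphi$ has a model of size $\lambda$.

*Proof.* Partition $\lambda$ into countably infinite sets $I_A$, indexed by the finite sets $A\subseteq\lambda$. For finite $v\subseteq\lambda$ put
$$D(v)=\bigcup\{A\cup I_A: I_A\cap v\ne\emptyset\}.$$
This set is countable and increases with $v$. Fix $\pi:\omega\to\omega$ with all fibres infinite.

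Let $\mathbb Q$ consist of the members of $K$ with universe contained in $\lambda$ that satisfy $f(v)\subseteq D(v)$ for all $v$, and in which every $u$ with $h(u)>0$ satisfies at least one of the following.

- **(S1)** Some $d\in u\setminus\{s(u)\}$ lies in $D(u\setminus\{d\})$.
- **(S2)** $s(u)=s_0(u)$, $\ \pi(c(u))=c_0(u)$ and $h(u)>h_0(u)$.

A condition $B$ is stronger than $A$ if $A\preceq B$.

*Compatibility.* Suppose $B_0,B_1\in\mathbb Q$ intersect in a common closed substructure. We amalgamate them in $\mathbb Q$. For mixed $v$, put $f(v)=D(v)\cap(B_0\cup B_1)$. For mixed $u$ with $|u|\ge3$, choose the fresh value $c(u)$ in $\pi^{-1}(c_0(u))$. There are two cases for $h(u)$ and $s(u)$.

Suppose $u$ is the union of critical twins, one of which satisfies (S1) with witness $d$. Put $h(u)=0$ and $s(u)=d$. The element $d$ lies in the common part of the twins, so $u\setminus\{d\}$ is mixed and $d\in f(u\setminus\{d\})$. Thus (K1) and (K2) hold.

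In all other cases put $s(u)=s_0(u)$ and $h(u)=h_0(u)+1$, so that (S2) holds. If $u$ is the union of critical twins $u_0,u_1$, then both satisfy (S2). They are therefore twins for the given ranking, and $h(u)\le h_0(u_k)<h(u_k)$ for $k=0,1$. So (K2) holds.

*The ccc.* Given uncountably many conditions, pass to a Δ-system with root $A$. Discard the countably many whose part outside $A$ meets $D(A)$. In the remaining conditions $A$ is closed, and two of them induce the same structure on $A$. These two are compatible.

*Density.* Any point can be added to a condition by amalgamating with a one-point structure.

Next let $A\preceq C\in\mathbb Q$ and $A\preceq B\in K$. Amalgamate $C$ and a copy of $B$ over $A$ in $K$, choosing the new elements from $I_C\setminus C$. If $v$ contains a new element, then $D(v)$ contains the whole amalgam, so $f(v)\subseteq D(v)$. If $u$ contains a new element $x$, then any $d\in u\setminus\{s(u),x\}$ witnesses (S1). So the amalgam is a condition.

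Thus $\lambda$ dense sets take care of all points and all instances of the extension axioms. By MA some filter meets them all. Its union is a model of $\varphi$ with universe $\lambda$. ∎

## 7. Proofs of Theorem B and Corollary C

**Proof of Theorem B.** In $V^{\mathbb P}$, the cardinal $\lambda$ carries a ranking, and this persists in further extensions. Lemmas 2.3 and 6.2 give the models of size $\lambda$.

Since $|\mathbb P|=\lambda$, GCH holds in $V^{\mathbb P}$ at all cardinals $\ge\lambda$. So $(\beth_{\omega+2})^+\le\lambda^{+(\omega+3)}$ there. By Lemma 2.2, in a ccc extension of $V^{\mathbb P}$ no set of size $\ge\lambda^{+(\omega+3)}$ carries a ranking. By Lemmas 2.3 and 6.1, neither sentence has a model of such a size. ∎

**Proof of Corollary C.** Start with GCH and force with $\mathbb P$ for $\lambda=\aleph_{\omega_1+1}$. Then use the usual ccc iteration to force $\mathrm{MA}+2^{\aleph_0}=\kappa$, where $\kappa\ge\aleph_{\omega_1+\omega+3}$ is any regular cardinal.

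Part 1 follows from Theorem B and the downward Löwenheim–Skolem theorem. Part 2 follows from Lemma 2.1 and Shelah's fact 4 in the introduction. Part 3 follows from Proposition 3.3, since a reduction system remains one in every cardinal-preserving extension.

Together with Shelah's fact 3, part 1 shows that the conjecture is independent of ZFC. ∎

Two questions remain. We do not know whether Theorem A holds with pairs in place of triples, or whether it holds for every $\lambda$ without the restriction on inaccessible cardinals.
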